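# On the chaotic motion of point vortices with circulations of arbitrary signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the motion of five or more point vortices in the plane or on the sphere has positive topological entropy for every choice of nonzero circulations, whatever their signs and their sum. For four vortices the same holds for almost all circulations, and whenever three of them have the same absolute value. In particular, every system of at least four unit vortices and antivortices is chaotic. No circulation is assumed to be small.

*Keywords*: point vortices; topological entropy; splitting of separatrices

## 1 Introduction

In his dissertation of 1877 Gröbli [1] integrated the equations of three point vortices, see also [2, 3]. A century later the computations of Novikov and Sedov [4] and of Aref and Pomphrey [5] indicated that four vortices can move chaotically. Eckhardt and Aref [6] found the same for vortices of both signs, in collisions of two dipoles. Chaos is now expected for every $N\ge4$ and all circulations. The proofs known to us, however, use a weak vortex as a small parameter. Ziglin [7] treated three equal vortices and a passive one, Koiller and Carvalho [8] two strong opposite vortices and two weak ones, and Castilla, Moauro, Negrini and Oliva [9] three equal vortices and a weak one. For the sphere see [10].

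Here the circulations are given in advance and may have any signs. We call a planar system *chaotic* if the flow of the relative positions has a compact, collision-free invariant set of positive topological entropy. On the sphere we require this of the flow itself. We shall prove the following, both in the plane and on the sphere.

* *Every system of $N\ge5$ vortices with nonzero circulations is chaotic.*
* *Four vortices are chaotic for all circulations outside a closed set of measure zero, and whenever three circulations have the same absolute value. Two dipoles $(1,-1,g,-g)$ are chaotic for $g=1$ and for all $g\in(0,1)$ outside a discrete set.*

## 2 Review of the perturbative argument and its limitations

In suitable units the positions $z_j=x_j+iy_j$ obey

$$\dot z_j=i\sum_{k\ne j}\frac{\Gamma_k}{\bar z_j-\bar z_k},\qquad H=-\sum_{j<k}\Gamma_j\Gamma_k\log|z_j-z_k|, \tag{1}$$

with canonical pairs $(x_j,\Gamma_jy_j)$. The impulses $\mathcal P=\sum\Gamma_jz_j$ and $\mathcal I=\frac12\sum\Gamma_j|z_j|^2$ are conserved. A common nonzero factor in the circulations only rescales or reverses time.

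Like Khanin [11], we obtain a small parameter by grouping the vortices into distant clusters. A cluster $A$ with total circulation $\Gamma_A\neq0$ has a centre of vorticity $c_A$, internal variables $u_j=z_j-c_A$ and an energy $H_A$. Summing over $A$, we put

$$I_A=\tfrac12\sum\Gamma_j|u_j|^2,\qquad Q_A=\sum\Gamma_ju_j^2,\qquad \kappa_A=\tfrac12\sum_{j<k}\Gamma_j\Gamma_k .$$

The action $I_A$ is conjugate to a clockwise rotation angle $\phi_A$. Where $I_A\ne0$,

$$H_A=f-\kappa_A\log|I_A|, \tag{2}$$

and $f$ depends only on the shape of the cluster. The critical points of $f$ are the relative equilibria. They rotate with angular velocity $\Omega=\kappa_A/I_A$.

Suppose that there are two clusters $A,B$, and let $Z=c_B-c_A$ and $\gamma=1/\Gamma_A+1/\Gamma_B$. We remove the Euclidean symmetry by restricting $H$ to the symplectic submanifold

$$\Sigma=\begin{cases}\{\mathcal P=0,\ \mathcal I=1/(2\gamma\epsilon^2),\ Z>0\},&\gamma\ne0,\\ \{\mathcal P=\Gamma_B/\epsilon,\ \mathcal I=0,\ \operatorname{Im}c_A=0\},&\gamma=0.\end{cases} \tag{3}$$

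The flow on $\Sigma$ is the original one modulo rotations in the first case, and modulo translations in the second. So it suffices to find a compact invariant set of positive entropy in $\Sigma$.

In both cases $Z^2=\epsilon^{-2}-2\gamma(I_A+I_B)$, and the symplectic form is that of the internal variables. Expanding the logarithms gives $H=\Gamma_A\Gamma_B\log\epsilon+H_\epsilon$, where

$$\begin{aligned}H_\epsilon={}&H_A+H_B+\epsilon^2\big[(\Gamma_A+\Gamma_B)(I_A+I_B)+\tfrac12\operatorname{Re}(\Gamma_BQ_A+\Gamma_AQ_B)\big]\\&+\epsilon^3(U_A+U_B)+\epsilon^4\big[\tfrac32\operatorname{Re}(Q_AQ_B)+U_A'+U_B'\big]+O(\epsilon^5).\end{aligned} \tag{4}$$

Here $U_A$ depends only on the variables of $A$, and $U_A'$ only on those and $I_B$. The same holds with $A$ and $B$ exchanged. Every Taylor coefficient is a trigonometric polynomial in the rotation angles.

From now on $A$ is a triple with $\kappa_A\ne0$. By a *cycle* we mean a closed directed chain of separatrices of $f$ joining nondegenerate saddles. It may be a single homoclinic loop. For a motion of the isolated triple along one separatrix we define

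$$F(\nu)=\int_{-\infty}^{\infty}(\dot Q_A-2i\Omega Q_A)\,e^{i\nu t}\,dt. \tag{5}$$

The integrand vanishes at relative equilibria, so it decays exponentially.

Let $B$ be a single vortex. The system then has two degrees of freedom, and the saddles give hyperbolic periodic orbits, which persist on a fixed energy level. By (4), the function $\tilde I=I_A-\epsilon^2\Gamma_B\operatorname{Re}Q_A/(2\Omega)$ satisfies

$$\frac{d\tilde I}{dt}=-\frac{\epsilon^2\Gamma_B}{2\Omega}\operatorname{Re}(\dot Q_A-2i\Omega Q_A)+O(\epsilon^3).$$

On each perturbed periodic orbit $H_\epsilon=f_*-\kappa_A\log|\tilde I|+\epsilon^2(\Gamma_A+\Gamma_B)\tilde I+O(\epsilon^3)$, where $f_*$ is the value of $f$ on the cycle. Thus $\tilde I$ has the same value on all these orbits, up to $O(\epsilon^3)$. The Poincaré–Melnikov formula [12] therefore gives the splitting of the invariant manifolds, measured by $I_A$, as

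$$-\frac{\epsilon^2\Gamma_B}{2\Omega}\operatorname{Re}\big(e^{2i\vartheta}F(0)\big)+O(\epsilon^3),$$

where $\vartheta$ labels the rotated copies of the separatrix motion. Simple zeros of the leading term give transverse intersections, and a cycle of transverse intersections gives a horseshoe [12, 13]. We obtain the following criterion.

*If $F(0)\ne0$ on every separatrix of a cycle, then the triple together with any fourth vortex is chaotic.*

This argument leaves two difficulties. The number $F(0)$ is determined by the circulations and might vanish. Moreover, further vortices bring neutral directions, along which orbits may drift out of the perturbative region. We study $F(0)$ in Section 3 and remove both difficulties for $N\ge5$ in Sections 4 and 5.

## 3 Four vortices

Let $d_1=z_2-z_3$ and cyclically, let $s_j=|d_j|^2$, and let $\Delta$ be the oriented area of the triple. We fix its size by

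$$\sum_j(s_j-1)/\Gamma_j=0 . \tag{6}$$

Then $\Omega=\Gamma_A$ and $H_A=\frac12\Gamma_1\Gamma_2\Gamma_3\Psi$, where

$$\Psi=\sum_j\psi(s_j)/\Gamma_j,\qquad\psi(s)=s-1-\log s.$$

Equations (1) give

$$\dot s_3=4\Gamma_3\Delta\Big(\frac1{s_1}-\frac1{s_2}\Big)\ \text{and cyclically},\qquad \dot Q_A-2i\Omega Q_A=2i\Gamma_1\Gamma_2\Gamma_3\sum_j\frac{d_j^2}{\Gamma_j}\Big(\frac1{s_j}-1\Big). \tag{7}$$

A separatrix that persists when the circulations vary depends on them analytically. The decay in (5) is uniform for nearby complex circulations, so $|F(0)|^2$ is real analytic. By (7) this remains true across $\Gamma_A=0$.

**A triple with both signs.** Assume that

$$\Gamma_1,\Gamma_2>0,\qquad -\Gamma_3\ge\min(\Gamma_1,\Gamma_2). \tag{8}$$

Then $\kappa_A<0$, and $s=(1,1,1)$ is a nondegenerate saddle of $\Psi$ on the plane (6). It represents the two equilateral triangles.

For fixed $s_3\in(0,1)$, the function $\Psi$ is strictly convex on the segment (6) and tends to $+\infty$ at both ends. Its minimum lies at $s_1=s_2$. The minimum is negative because $\psi$ is strictly convex, $\psi(1)=0$ and $1/|\Gamma_3|<1/\Gamma_1+1/\Gamma_2$. Hence two branches of $\{\Psi=0\}$ leave the saddle towards $s_3=0$, one with $s_1<s_2$ and one with $s_1>s_2$.

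As $s_3\to0$, exactly one of $s_1,s_2$ tends to zero, which violates the triangle inequality. So each branch reaches the conic $\Delta=0$, and we claim that it does so transversally. At a tangency, Lagrange's rule would give real numbers $d_j$ with

$$d_1+d_2+d_3=0,\qquad 1/d_j-d_j=\ell\Gamma_j .$$

Since $s_3<1$, we may take $\ell>0$, and then $-1<d_3<0$. Each of $d_1,d_2$ lies in $(0,1)$ or below $-1$. The vanishing sum forces both into $(0,1)$, with $d_1+d_2=|d_3|$. As $1/d-d$ decreases for $d>0$, this implies $|\Gamma_3|<\Gamma_1,\Gamma_2$, contrary to (8).

The motion along each branch therefore passes through a collinear position and returns with the opposite orientation. By (7) the two resulting separatrices join the equilateral triangles in opposite directions. They form a cycle throughout the connected region (8).

For the circulations $(1,1,-1)$ one of them is

$$z_1-z_3=e^{i\alpha},\quad z_2-z_3=(\tfrac12+ih)e^{i\alpha},\quad \dot\alpha=\frac1{h^2+\frac14},\quad h=-\frac{\sqrt3}2\tanh\frac{\sqrt3\,\alpha}2,$$

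as substitution into (1) shows. The other is obtained by exchanging the equal vortices. The integrand of $F(0)$ equals $-4h\dot he^{2i\alpha}$, whence

$$F(0)=-3i\int_{-\infty}^\infty\frac{e^{2i\alpha}\,d\alpha}{\cosh^2(\sqrt3\,\alpha/2)}=-\frac{8\pi i}{\sinh(2\pi/\sqrt3)}\ne0. \tag{9}$$

By analyticity the criterion holds almost everywhere in (8). It also holds for $(1,g,-1)$ outside a discrete set of $g\in(0,1)$.

**A positive triple.** The shapes now form a sphere, the double of the elliptic disc $\Delta^2\ge0$ in the plane (6). The three collisions, where $f=+\infty$, divide its equator into three arcs. As $\Psi$ is strictly convex, its only critical points off the equator are the two equilateral minima.

On the arc where vortex $i$ lies in the middle, critical points correspond to those of the strictly convex function $\sum\psi(|d_j|^2)/\Gamma_j$ of the lengths, under the constraint $|d_i|=|d_j|+|d_k|$. Indeed, minimizing over the size restores (6). There is thus one critical point on the arc, a nondegenerate minimum along it. Towards the interior $\Psi$ decreases to first order in $\Delta^2$, so this point is a nondegenerate saddle, cf. [2, 3].

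We shall need to know when two saddle values $\Psi_i$ coincide. Put $\eta(x)=\max_{d>0}(4xd-\psi(d^2))$, so that $\eta'(x)=4(x+\sqrt{1+x^2})$. Convex duality gives

$$-\Psi_i=\min_\ell\Big[\sum_j\frac{\eta(-\ell\Gamma_j)}{\Gamma_j}+8\int_0^\ell\sqrt{1+\Gamma_i^2x^2}\,dx\Big].$$

The bracket is convex with derivative $-4$ at $\ell=0$, so its minimum lies at $\ell>0$. Hence $\Gamma_i<\Gamma_j$ implies $\Psi_i>\Psi_j$. In particular, *saddles on the same level differ only by a relabelling of equal vortices.*

Let $\Gamma_1$ be the smallest circulation. We single out two cycles.

* Above the highest saddle level the sphere consists of three discs around the collisions. The cycle $\mathcal C_+$ bounds the disc around $z_1=z_2$. It is a homoclinic loop if $\Gamma_1<\Gamma_2$, and has two saddles if $\Gamma_1=\Gamma_2$.
* Below the lowest saddle level there is one disc in each hemisphere. The cycle $\mathcal C_-$ bounds one of them.

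Each of these discs occupies at most one sector at any saddle, so both cycles are simple closed curves.

For three unit vortices write $z_j=(a\varpi^j+b\varpi^{-j})/\sqrt3$ with $\varpi=e^{2\pi i/3}$. Then $Q_A=2ab$ and $H_A=-\log|a^3-b^3|$. Here it is convenient to fix the size by $|a|^2=1+u$, $|b|^2=1-u$. On the separatrices $\Omega=\frac32$ and $|a^3-b^3|=2$, so $W=\bar a^3b^3$ has real part $3u^2-1$. The equations of motion become

$$\frac{\dot a}a=\frac{3i}4\Big((1+u)^2-\frac W{1+u}\Big),\qquad\frac{\dot b}b=\frac{3i}4\Big((1-u)^2-\frac{\bar W}{1-u}\Big).$$

They imply

$$\dot u^2=\tfrac94u^2(3-6u^2-u^4),\qquad \frac d{dt}\arg Q_A=3-\frac{3u^2(1+u^2)}{2(1-u^2)} .$$

Up to a time shift and a rotation, $u^{-2}=1+\frac2{\sqrt3}\cosh(3\sqrt3\,t)$ and

$$Q_A=2e^{3it}\,\frac{x+i}{x+e^{i\pi/6}},\qquad x=e^{3\sqrt3\,t}.$$

Since $|e^{i\pi/6}-i|=1$, on every separatrix

$$|F(0)|=2\left|\int_0^\infty\frac{x^{i/\sqrt3}\,dx}{(x+e^{i\pi/6})^2}\right|=\frac{2\pi e^{-\pi/(6\sqrt3)}}{\sqrt3\,\sinh(\pi/\sqrt3)}=:F_*\ne0. \tag{10}$$

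Next consider the loop $\mathcal C_+$ for $(1,1+\delta,1+\delta)$ with $I_A=1$. As $\delta\downarrow0$ it tends to a cycle of two of these separatrices. The integrand of (5) is bounded by a constant times the speed of the shape, so short arcs near the saddles contribute little. Hence

$$|F(0)|=F_*|1+e^{i\Theta(\delta)}|+o(1).$$

The phase $\Theta$ is continuous. Up to a bounded term it is $2\Omega$ times the time spent near the second saddle, which tends to infinity. So $|F(0)|^2$ is a nonzero analytic function on the connected region $0<\Gamma_1<\Gamma_2,\Gamma_3$, and the criterion holds for almost every positive triple.

Among four circulations either three have the same sign, or there are two of each sign. In the second case we make the one of least absolute value positive and find a triple satisfying (8). We exclude the hyperplane $\Gamma_A=0$. Together with (9) and (10), this proves all our assertions on four vortices in the plane.

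## 4 Orbits with prescribed itineraries

We control the neutral directions by minimizing the action under constraints, in the manner of Mather [14], Séré [15] and Bessi [16]. The estimates must not depend on derivatives with respect to the neutral angles, so we give the argument in full.

Let $x=(q,\varphi)\in\mathbb R\times\mathbb T$, where $\mathbb T$ is a flat torus of fixed dimension. The momenta are $P=(p,I)$, and a prime denotes the derivative in a time $\theta$. All functions have period $2\pi$ in $\theta$ and $2\pi l$ in $q$, for a fixed integer $l$. We fix the following data:

* positive constants $r,C$;
* Lipschitz functions $P_0(q)=(p_0(q),c)$ and $V(q)=(w(q),\beta(q))$, where $c$ is constant and $w\ge0$ vanishes exactly on $2\pi\mathbb Z$;
* a continuous function $m(q,P,\theta)$ with $|m|\le CD^2$, where $D=w(q)+|P-P_0(q)|$.

Let $q_k$ solve $q'=w(q)$ with $q_k(0)=(2k+1)\pi$. We assume that each of the functions

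$$M_k(\theta)=\int_{-\infty}^\infty m\big(q_k(s),P_0(q_k(s)),\theta+s\big)\,ds$$

takes both signs.

Consider a smooth Hamiltonian $K(x,P,\theta)$ on the tube $|P-P_0(q)|\le r$. Suppose that there are numbers $\sigma,\rho,\mu\in(0,1]$, a positive integer $n$ and a constant vector $b$, $|b|\le1$, such that

1. $C^{-1}\le K_{PP}\le C$;
2. $|K|\le\sigma w^2+\rho$ and $|K_P-V-(0,b)|\le\sigma w+\rho$ at $P=P_0(q)$;
3. $|K_\theta-\mu m|\le\sigma\mu D^2+\rho$;
4. $|P(\theta_1)-P(\theta_2)|\le C|\theta_1-\theta_2|+\sigma$ along solutions in the tube, for $|\theta_1-\theta_2|\le1$;
5. $(\operatorname{diam}\mathbb T)^2\le\sigma n$ and $n^{-1/2}+n\rho\le\sigma\mu$.

*If $\sigma$ is small enough in terms of the fixed data, then the period map of $K$, with $q$ taken modulo $2\pi l$, has a compact invariant set of positive entropy whose orbits stay in the tube.*

In the proof, constants depend only on the fixed data, and $o(1)$ tends to zero uniformly as $\sigma\to0$.

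**Extension.** Choose a smooth periodic $\bar P(q)$ within $r/8$ of $P_0$. Replace $K$ by $\chi(P-\bar P)K+C_1\Phi(P-\bar P)$. The cut-off $\chi$ equals one up to radius $r/2$ and vanishes beyond $3r/4$. The convex function $\Phi$ vanishes up to radius $r/4$, and its Hessian is bounded everywhere and uniformly positive beyond $r/2$.

For large $C_1$ the new Hamiltonian satisfies condition 1 everywhere, with another constant, and its flow is complete. It agrees with the old one for $|P-P_0|\le r/8$. Let $L$ be its Lagrangian. By Tonelli's theorem [17], minimizers with fixed endpoints and times exist and solve the equations of motion.

We use $\mathcal L=L-P_0(q)\cdot x'$, which differs from $L$ by a closed form. Put $e=x'-V(q)-(0,b)$. Conditions 1 and 2 give

$$C^{-1}|e|^2-C(\sigma w^2+\rho)\le\mathcal L\le C|e|^2+C(\sigma w^2+\rho). \tag{11}$$

They also show that $|e|$ and $|P-P_0|$ bound each other up to a constant factor and an error $O(\sigma w+\rho)$. Since $w^2\le 2wq'+|e|^2$, every curve satisfies

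$$\int_{\theta_1}^{\theta_2}w^2\,d\theta\le2\int_{q(\theta_1)}^{q(\theta_2)}w\,dq+\int_{\theta_1}^{\theta_2}|e|^2\,d\theta. \tag{12}$$

**A single passage.** A *passage* is a minimizer from $q=(2k-1)\pi$ to $q=(2k+1)\pi$, with arbitrary prescribed endpoints in $\mathbb T$ and a duration between $\pi n$ and $5\pi n$.

We compare it with a curve that follows $q_{k-1}$ and then $q_k$, joined during one unit of time in the middle. Its angles obey $\varphi'=\beta(q)+b+\mathrm{const}$, where the constant is $O(\operatorname{diam}\mathbb T/n)$. By (11), (12) and condition 5 this curve has action at most $o(1)$. The same inequalities then give, for the passage,

$$\int|e|^2=o(1),\qquad\int|P-P_0|^2=o(1),\qquad\int D^2=O(1). \tag{13}$$

Suppose that $|P-P_0|$ reached a fixed value $r'\le r/8$. By condition 4 it would stay above $r'/2$ for a time bounded below, contradicting (13). Therefore $\sup|P-P_0|=o(1)$, and the passage solves the original equations.

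By Gronwall's inequality, its first and last $T$ units of time converge to the corresponding parts of $q_{k-1}$ and $q_k$, for every fixed $T$. By (12) and (13), the integral of $D^2$ over the remaining part is at most

$$C\int_{q_{k-1}(T)}^{q_k(-T)}w\,dq+o(1), \tag{14}$$

which is small for large $T$.

By (13) there is a moment in the middle third of the passage at which $D=O(n^{-1/2})$. At that moment $K=o(\mu)$. We integrate $K'=K_\theta$ from there, using conditions 3 and 5 and the bound (14). If one passage ends and the next begins at $q=(2k+1)\pi$ at time $\theta$, the values $K^-$ and $K^+$ before and after the junction satisfy

$$K^+-K^-=-\mu M_k(\theta)+o(\mu). \tag{15}$$

**Gluing.** Choose $\theta_k^-<\theta_k^+$ in $[0,4\pi]$, periodically in $k$, with $M_k(\theta_k^-)>0>M_k(\theta_k^+)$. Take any sequence of integers with $n_0=0$ and $n_{k+1}-n_k\in\{n,2n\}$. For $|k|\le k_0$, minimize the total action of consecutive passages over their junction angles $\varphi_k\in\mathbb T$ and junction times

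$$\theta_k\in2\pi n_k+[\theta_k^-,\theta_k^+].$$

At an inner junction, the first variation of the action with respect to $\theta_k$ is $K^+-K^-$. By (15) it is negative at the left end of the interval and positive at the right end. The minimizing time is therefore interior, and $K^+=K^-$. Variation of $\varphi_k$ shows that $I$ is continuous. Since $K_p>0$ near the junction, so is $p$. The passages thus form one solution. Letting $k_0\to\infty$, we obtain a complete solution in $|P-P_0|\le r/16$ for every sequence $(n_k)$.

Suppose that two sequences first differ at some index $k>0$. Then one solution crosses $q=(2k+1)\pi$ while the other is far from both ends of a passage. There $w=o(1)$, by (14) and the bound on the velocity. We obtain $2^k$ uniformly separated orbits within $2nk+O(1)$ periods. The compact set of orbits that stay in this smaller tube has entropy at least $(\log2)/(2n)$, as claimed.

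## 5 Five and more vortices

We apply Section 4 to three basic systems. In each of them $A$ is a positive triple.

* **(I)** $B$ is a pair whose circulations have the same sign.
* **(II)** $B$ is a pair of opposite signs, with $\Gamma_B\ne0$ and $\kappa_A+\kappa_B\ne0$.
* **(III)** $B$ is one positive vortex, and the circulations in $A$ are equal.

Let $\varsigma$ be the sign of $1+\kappa_A/\kappa_B$ in case (II), and let $\varsigma=+$ otherwise. We use the cycle $\mathcal C_\varsigma$ at $I_A=1$, and denote its number of saddles by $l$.

When all vortices of $B$ are positive, we also allow a version in which the overall rotation is not removed. We then write $\mathcal I=J/(2\gamma\epsilon^2)$ with $J$ near $1$. Up to a constant the Hamiltonian is

$$H_{\epsilon/\sqrt J}-\tfrac12\Gamma_A\Gamma_B\log J. \tag{16}$$

It does not contain the angle conjugate to $J$, whose period is $O(\epsilon^{-2})$. In either version $H_0$ denotes the Hamiltonian at $\epsilon=0$.

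**The frequency.** An isolated pair has $Q_B(t)=Q_B(0)e^{i\nu t}$, and $\nu$ ranges over a half-line as the size of the pair varies. This removes the first difficulty of Section 2.

Indeed, $F$ is analytic on the real axis. If it vanished identically, then $\dot Q_A=2i\Omega Q_A$, and $|Q_A|$ would keep its value $2I_A$ from the collinear saddle. For positive circulations this equality holds only in collinear positions, whereas a separatrix does not lie in the equator. We may therefore fix the size of $B$ so that $F(\nu)\ne0$ on every separatrix of the cycle and $\nu/\Omega$ is irrational. In case (III) we put $\nu=0$ and use (10).

**Coordinates along the cycle.** Given any $C_2>0$, there are canonical coordinates $(q,y)$ near the cycle, with $q\in\mathbb R/2\pi l\mathbb Z$, in which the cycle is a Lipschitz graph $y=y_0(q)$ and along it

$$f_y\asymp\operatorname{dist}(q,2\pi\mathbb Z),\qquad\varsigma f_{yy}>C_2f_y^2. \tag{17}$$

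To construct them, note that $f_y=\{q,f\}$ and $f_{yy}=\{q,\{q,f\}\}$ depend only on the choice of $q$. Near a saddle take canonical coordinates with $f=f_*+\lambda\xi_1\xi_2+\dots$ and $\lambda>0$, in which the enclosed disc occupies the sector $\xi_1>0$, $\varsigma\xi_2>0$. The function $q=\xi_1-\varsigma\xi_2$, shifted by a multiple of $2\pi$, satisfies (17) there.

Along a separatrix use the time and energy $(\tau,f)$ as coordinates. Then

$$f_y=q_\tau,\qquad f_{yy}=q_\tau^2\,\partial_\tau(q_f/q_\tau).$$

We need both $q$ and $\varsigma q_f/q_\tau-C_2\tau$ to have positive derivative. This already holds for large $|\tau|$. The second function tends to $\pm\infty$ as $\tau\to\pm\infty$, since $\varsigma f_{yy}/f_y^2$ grows exponentially. Both functions can therefore be interpolated with positive derivative. They prescribe the first jet of $q$ along the cycle, and we take any smooth extension. We obtain $y$ by integrating the area form along the fibres of $q$ from a smooth closed transversal.

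The circle bundle over this annulus is trivial. After adding a constant to $y$, we can choose $\phi_A$ so that the Liouville form of the triple is $I_A\,d\phi_A+p\,dq$, with $p=I_Ay$. On the cycle, (2) then gives $\dot\phi_A=-\Omega-y_0f_y$.

The last term can be made uniformly small without affecting (17). A periodic shift of $\phi_A$ subtracts from $y$ an arbitrary smooth function of $q$ with mean zero. We subtract $\bar y-\tilde y$, where $\bar y$ is a smooth approximation of $y_0$, and $\tilde y$ has the same mean as $\bar y$ but $\tilde yf_y$ is small. Such a $\tilde y$ exists because $\int dq/f_y$ diverges.

Consequently $\theta=\pm(\phi_A+\phi_B)$, with a suitable sign, increases at a positive rate along the cycle. In case (III) we take $\theta=-\phi_A$. We use $\theta$ as the new time. The angles $\varphi$ consist of $\phi_A$ in cases (I) and (II), and of the angle conjugate to $J$ when it is present.

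**Convexity.** Write $a=\delta I_A/I_A$, and let $a_i$ be the relative variations of the other actions. Each of these actions enters $H_0$ through a term $-\kappa_i\log|I_i|$. The Hessian of $H_0$ in the momenta is

$$f_{yy}\,\delta y^2-2f_y\,\delta y\,a+\kappa_Aa^2+\sum_i\kappa_ia_i^2. \tag{18}$$

Outside case (II) all $\kappa_i$ are positive, and (18) is positive definite for $C_2>1/\kappa_A$.

In case (II) we restrict (18) to the energy level, where $\kappa_Ba_B=f_y\,\delta y-\kappa_Aa$. It becomes $f_{yy}\,\delta y^2$ plus a fixed quadratic form in $f_y\,\delta y$ and $a$, in which $a^2$ has the coefficient $\kappa_A(1+\kappa_A/\kappa_B)$. For large $C_2$ it is definite of sign $\varsigma$.

**Normal form.** Let $\mathcal N$ be the manifold on which the shape of $A$ is a saddle of the chosen level. A canonical transformation generated by $\epsilon^kS$ changes the term of order $\epsilon^k$ by $-\dot S$, where $\dot S=\{S,H_0\}$.

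Consider first jets along $\mathcal N$ in a Fourier mode of frequency $\omega$. On them the operator $S\mapsto\dot S$ has the eigenvalues $i\omega$ and $i\omega\pm\lambda$, where $\lambda\ne0$ is real. By our choice of $\nu$, we have $\omega\ne0$ in every nonconstant mode. Only finitely many modes occur up to a given order, so we can divide by these eigenvalues on a fixed neighbourhood of the chosen actions. After finitely many steps,

$$H=H_0+\epsilon^2h_\epsilon+\sum_{k=2}^{14}\epsilon^kG_k+O(\epsilon^{15}) \tag{19}$$

in $C^2$. Here $h_\epsilon$ depends only on the actions, and each $G_k$ vanishes to second order on $\mathcal N$.

We extend the jets of $S$ smoothly, in the same Fourier mode and invariantly under relabellings of equal vortices. By Section 3, $h_\epsilon$ is then the same at all saddles of the cycle. For a term depending only on $\phi_B$ and the actions we take $S$ of the same form, which removes its dependence on $\phi_B$ entirely. For a term not involving $B$ we take $S$ independent of $B$.

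By (4), the first term of (19) that depends on $\theta$ is then $\mu G$. At $J=1$,

$$G=\operatorname{Re}(Q_AY-\dot S),\qquad(\mu,Y)=\begin{cases}(\epsilon^4,\tfrac32Q_B)&\text{in cases (I), (II)},\\(\epsilon^2,\tfrac12\Gamma_B)&\text{in case (III)}.\end{cases}$$

The function $G$ does not depend on $\varphi$, and $S=Q_AY/(i(2\Omega+\nu))$ on $\mathcal N$. Integration along an unperturbed separatrix motion gives

$$\int_{-\infty}^\infty G\,dt=\operatorname{Re}\frac{i\,Y(0)F(\nu)}{2\Omega+\nu}. \tag{20}$$

As a function of the initial value of $\theta$, this is a nonzero harmonic of period $\pi$.

We fix the energy at the value that the truncated Hamiltonian (19) takes on $\mathcal N$ at the chosen actions. We solve for the momentum $p_\theta$ conjugate to $\theta$, and write it as its chosen value minus $K(x,P,\theta)$. Let $P_0=(y_0(q),c)$ describe the unperturbed cycle, and put

$$V=\partial_PH_0/\partial_{p_\theta}H_0\ \text{ on the cycle},\qquad m=G_\theta/\partial_{p_\theta}H_0\ \text{ on the unperturbed level}.$$

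By (17) the distance to $\mathcal N$ is $O(D)$. The functions $M_k$ are the derivatives of (20) with respect to the initial value of $\theta$, so they take both signs.

Condition 1 follows from (18). If $\varsigma=-$, we first replace $K(x,P,\theta)$ by $-K(x,-P,\theta)$. Conditions 2 and 3 follow from (19), with $\sigma=O(\epsilon)$ and $\rho=O(\epsilon^{15})$; the vector $b$ is the frequency shift caused by $\epsilon^2h_\epsilon$. Condition 4 holds because $K_x$ is bounded. Condition 5 holds with $n=\lceil\epsilon^{-10}\rceil$. Thus the three basic systems are chaotic for small $\epsilon$.

**Splitting a vortex.** In case (I), fix $\epsilon$. Replace a vortex of circulation $g_1+g_2$, where $g_1g_2>0$, by a pair with the same centre and with relative position $\delta\sqrt{J_1}\,e^{-i\vartheta}$ in the frame $Z>0$. The action $J_1\approx1$ is conjugate to the rescaled angle $g_1g_2\delta^2\vartheta/(2g_1+2g_2)$. Up to a constant, the Hamiltonian changes by

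$$-\tfrac12g_1g_2\log J_1+R_1 . \tag{21}$$

As $\delta\to0$, the remainder $R_1$ tends to zero together with its derivatives in $J_1$, $\vartheta$ and the old variables. We may repeat this a prescribed finite number of times, choosing each size after all the previous ones. The new logarithms are included in $H_0$. They preserve convexity, and the fixed data of Section 4 do not depend on the sizes. Conditions 1–3 and 5 involve no derivatives in the rescaled angles, so they persist.

For condition 4, let $H^{(i)}$ be the Hamiltonian after $i$ splittings. Along the final flow

$$\dot H^{(i)}=\sum_{k>i}\{H^{(i)},R_k\}.$$

These brackets differentiate $R_k$ only in older variables, so they are as small as we please. By (21), $\log J_i$ is, up to a constant, a fixed multiple of $H^{(i)}-H^{(i-1)}-R_i$. It therefore varies arbitrarily little in unit time. The original momenta still have bounded derivatives. Condition 4 follows, and the split system is chaotic.

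**Adding a distant vortex.** Once all sizes are fixed, the same verification tolerates any smooth perturbation of the Hamiltonian that is small enough in $C^2$. Start from the version (16), possibly with splittings. Regard the whole system as one cluster and a further vortex, of any circulation, as the other. By (4), the new reduced Hamiltonian is an arbitrarily small perturbation of the old one when this vortex is far enough away. The enlarged system is therefore chaotic.

**All circulations.** Let $N\ge5$. We may assume that at least half of the circulations are positive.

If none of them, or at least two, are negative, we merge vortices of equal sign until a system of type (I) remains. We then split them again.

If exactly one is negative and $N\ge6$, we treat the positive vortices in this way and add the negative one far away.

There remain four positive circulations and one negative circulation $-g$. If three positive ones are equal, we use (III) and add the negative vortex far away. Otherwise we pair the negative vortex with a positive one of circulation $x$, and let $A$ consist of the other three. This is a system of type (II) unless

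$$x=g\qquad\text{or}\qquad2\kappa_A/x=g.$$

The quotient $2\kappa_A/x$ is strictly smaller for a larger choice of $x$, so each equation excludes at most one value. An admissible choice thus exists if the positive circulations take at least three values. If they are $x,x,x',x'$, both choices could fail only if, after relabelling, $x'=g=(2xx'+x'^2)/x$. This is impossible. Hence every planar system with $N\ge5$ is chaotic.

## 6 Vortices on the sphere

On a sphere of radius $R$ the Hamiltonian is (1) with chordal distances, and changing $R$ only rescales time. We use the area-preserving chart

$$z\mapsto\Big(z\sqrt{1-|z|^2/4R^2},\ R-|z|^2/2R\Big).$$

In it the symplectic form is the planar one. The conserved momentum is given by $\mathcal I$ and $\mathcal P_R=\sum\Gamma_jz_j\sqrt{1-|z_j|^2/4R^2}$. As $R\to\infty$, the Hamiltonian and $\mathcal P_R$ converge to $H$ and $\mathcal P$ with all derivatives on compact collision-free sets.

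Take the manifold $\Sigma$ of the outermost division into two clusters, and define $\Sigma_R$ by (3) with $\mathcal P_R$ in place of $\mathcal P$. Near a given compact part of $\Sigma$ it is a graph over $\Sigma$, and the two symplectic forms differ by a small exact form. Moser's argument [18] identifies them by a symplectic embedding close to the identity. The reduced spherical Hamiltonian thus becomes an arbitrarily small smooth perturbation of the planar one.

Both the horseshoes of Section 3 and the construction of Section 5 survive such a perturbation. We obtain a compact invariant set $\Lambda\subset\Sigma_R$ of positive entropy. The flow on $\Sigma_R$ is the spherical flow modulo rotations about the momentum axis. It lifts to a flow on $S^1\times\Lambda$, which maps boundedly finite-to-one onto a compact invariant set of the spherical system. That set has positive entropy too.

## 7 Conclusions

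We have shown that five or more point vortices always admit chaotic motions. This includes systems with both signs and systems of zero total circulation. A distant pair drives a separatrix of a triple at an adjustable frequency, and the convexity of $-\log I$ lets us keep all remaining degrees of freedom under control for infinite time.

Four vortices leave no frequency to adjust, and for them our result is not complete. We have not excluded circulations for which $F(0)$ vanishes on some separatrix of every available cycle. Whether such exceptional systems exist, and whether they are chaotic, remains open. We also make no claim that the chaotic sets constructed here have positive volume.
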